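# Zero-cycles on abelian varieties of dimension at most five in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an abelian variety of dimension at most five over an algebraically closed field of characteristic $p$. We show that if all slopes of $H^n(A)$ are at least one, then $H^n(A)$ is supported on a divisor, and the Pontryagin product of any $n$ zero-cycles of degree zero vanishes. This proves the generalized Bloch conjecture for zero-cycles on $A$, together with the criterion for coniveau one predicted by Grothendieck. We deduce the same result for all products of elliptic curves and abelian surfaces, and show that the Griffiths group of an abelian threefold of $p$-rank at most one is torsion.

## 1. Introduction

Let $A$ be an abelian variety of dimension $g$ over an algebraically closed field $k$ of characteristic $p>0$. The Chow group $CH_0(A)$, with rational coefficients, is a ring under the Pontryagin product $*$. The cycles of degree zero form an ideal $I(A)$. For an integer $n\ge1$, consider the following conditions.

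- (a) All slopes of the crystalline cohomology $H^n(A)$ are at least $1$.
- (b) The group $H^n(A,\mathbf Q_\ell)$ has *coniveau one*, i.e., it restricts to zero on a dense open subset of $A$.
- (c) $I(A_\Omega)^{*n}=0$ for every algebraically closed field $\Omega\supset k$.

It is well known that (c) implies (b), and that (b) implies (a). Grothendieck's generalized Tate conjecture [15, §10.3] predicts that (a) implies (b). The generalized Bloch conjecture (see Jannsen [19, §3]) predicts that (b) implies (c). We say that $A$ satisfies the *slope criterion* if the three conditions are equivalent for every $n$.

Bloch [2] proved (c) for $n>g$. For $n\le g$ the phenomenon belongs to characteristic $p$, since over $\mathbf C$ the holomorphic $n$-forms rule out (b) and (c). The criterion is known for supersingular abelian varieties (Fakhruddin [10]). For abelian varieties defined over a finite field it follows, through Honda–Tate theory, from the Tate conjecture for such varieties (cf. Milne and Ramachandran [23]), of which a proof was recently announced in [26]. Neither argument applies to the generic point of a nonsupersingular Newton stratum. To our knowledge, (b) and (c) were open even for $H^3$ of the generic abelian threefold of $p$-rank one.

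In this paper we prove the slope criterion for every abelian variety of dimension at most five, with no restriction on $k$ or $p$ (Theorem 5.1). For example, if $2\le g\le5$, then (c) holds with $n=g$ exactly when the $p$-rank is at most $g-2$. As consequences we obtain the criterion for a class of abelian varieties of arbitrary dimension (Corollary 5.2), and the algebraic triviality, up to torsion, of the Ceresa cycle of every curve of genus three and $p$-rank at most one (Corollary 5.3). We do not use [26].

The cycles which prove (c) come from characteristic zero. A family of cycles on a varying complex abelian variety has a self-intersection, which we push forward to a class on the moduli space. In characteristic $p$, the moduli space contains complete subvarieties along which the abelian variety is constant up to isogeny, the first examples being those of Moret-Bailly [24]. If our class has nonzero degree on such a subvariety, we obtain a nontrivial family of cycles on a single abelian variety (Proposition 3.2.1). We apply this to curves in their Jacobians, to Abel–Prym curves, and to the curves on theta divisors found by Izadi and van Straten [17] and by Izadi, Tamás and Wang [18].

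*Notation and conventions.* Chow groups and motives have rational coefficients. We fix a prime $\ell\ne p$. Cohomology is $\ell$-adic in characteristic $p$ and singular over $\mathbf C$, and Tate twists in cohomology are omitted. We put $W:=W(\overline{\mathbf F}_p)$, and identify $\mathbf C$ with an algebraic closure of the fraction field of $W$.

## 2. Zero-cycles and Newton polygons

**2.1.** *Motives.* We use contravariant Chow motives, so that
$$\operatorname{Hom}(\mathfrak h(X),\mathfrak h(Y)(m))=CH^{\dim X+m}(X\times Y).$$
Call a motive *divisible* if it is isomorphic to $M(-1)$ with $M$ effective. Direct summands of divisible motives are divisible.

Deninger and Murre [6] constructed a decomposition $\mathfrak h(A)=\bigoplus\mathfrak h^n(A)$. For $n\le g$, a polarization determines a further decomposition
$$\mathfrak h^n(A)\cong\mathfrak p^n(A)\oplus\mathfrak h^{n-2}(A)(-1),\tag{2.1}$$
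and an isomorphism $\mathfrak p^n(A)^\vee\cong\mathfrak p^n(A)(n)$ (Künnemann [21]). The realization of $\mathfrak p^n(A)$ is the primitive cohomology $P^n(A)$. Any homologically trivial endomorphism of these motives is nilpotent (Kimura [20]).

**Lemma 2.1.1.** *Condition* (c) *holds if and only if $\mathfrak h^n(A)$ is divisible. It implies* (b), *which implies* (a). *If* (c) *holds for the geometric generic fiber of an abelian scheme over an irreducible variety, then it holds for every geometric fiber.*

*Proof.* By Beauville [1] and [6], the summand $\operatorname{Hom}(\mathfrak h^i(A),\mathbf 1)$ of $CH_0(A)$ is spanned by the cycles $(\log[x])^{*i}$, and $I(A)^{*n}$ is the sum of the summands with $i\ge n$. Thus (c) says that $(\log[x])^{*n}=0$ for all geometric points $x$. This identity is preserved when the pair $(A,x)$ is specialized [12, §20.3], which proves the last assertion.

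If $\mathfrak h^n(A)$ is divisible then (c) holds, because $\operatorname{Hom}(M(-1),\mathbf 1)=0$ for effective $M$. Conversely, apply (c) to the generic point of $A$. We find that the projector defining $\mathfrak h^n(A)$ is supported on $A\times D$ for a divisor $D$. This gives (b). It also shows that the projector factors through $\mathfrak h(\widetilde D)(-1)$, where $\widetilde D$ is a smooth projective alteration of $D$. Hence $\mathfrak h^n(A)$ is divisible.

Under (b), the theory of weights shows that $H^n(A)$ is a quotient of $H^{n-2}(\widetilde D)$ by a Gysin map. Specialize to a finite field $\mathbf F_q$ without changing the Newton polygon of $A$. The eigenvalues of Frobenius on $H^n$ are then divisible by $q$, which is (a). $\square$

**2.2.** *Newton strata.* Let $\mathcal A$ be the moduli scheme over $W$ of principally polarized abelian varieties of dimension $g$ with symplectic level $\ell^2$ structure. Let $f:\mathcal X\to\mathcal A$ be the universal family, and let $G:=\mathrm{Sp}_{2g}(\mathbf Z/\ell^2)$. The Chern classes $\lambda_i$ of the Hodge bundle satisfy, in every characteristic,
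$$\lambda_g=0,\qquad 2\lambda_2=\lambda_1^2,\qquad \lambda_2^2=2\lambda_1\lambda_3-2\lambda_4\tag{2.2}$$
(van der Geer [13]). The class $\lambda_1$ is ample [11, V.2].

For $h<g$, let $\mathcal N_h\subset\mathcal A_{\overline{\mathbf F}_p}$ be the stratum where $H^1$ has slope $1/2$ with multiplicity $2h$, and the remaining slopes are $0$ and $1$. It is irreducible, and its generic $\ell$-adic monodromy group is open in $\mathrm{Sp}_{2g}(\mathbf Z_\ell)$ (Chai [4], Chai and Oort [5]). Its closure consists of all points whose Newton polygon lies on or above that of $\mathcal N_h$ (Oort [25]).

**Lemma 2.2.1.** *Suppose $3\le n\le g\le5$, and put $h:=g-n+2$. Every point of $\mathcal A_{\overline{\mathbf F}_p}$ satisfying* (a) *lies in the closure of $\mathcal N_h$.*

*Proof.* Let $\nu(i)$ be the sum of the $i$ smallest slopes of $H^1$. Condition (a) says that $\nu(n)\ge1$, so $\nu(g)\ge g/n$ by convexity. The Newton polygon is symmetric with integral vertices, so $\nu(g)\in\frac12\mathbf Z$. Therefore $\nu(g)$ is at least $1$, $3/2$ or $2$, according as $g-n$ is $0$, $1$ or $2$. In each case $\nu(g)\ge h/2$. Since the first $g$ slopes are at most $1/2$, we get
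$$\nu(i)\ge\max\{0,\,(i-g+h)/2\}\qquad(0\le i\le g).$$
The right side is the Newton polygon of $\mathcal N_h$. $\square$

**2.3.** *Isogeny families.* Let $A$ be a point of $\mathcal A(k)$. An *isogeny family* of $A$ is an irreducible projective variety $S$, with a morphism $S\to\mathcal A_k$, for which there is a quasi-isogeny $A\times S\to\mathcal X_S$ compatible with the polarizations.

**Lemma 2.3.1.** *If $A\in\mathcal N_h(k)$ and $h\ge2$, then $A$ has an isogeny family $S$ of dimension $d=\lfloor h^2/4\rfloor$ on which $\lambda_h=0$ and $\int_S\lambda_1^d>0$.*

*Proof.* Let $E$ be a supersingular elliptic curve. The polarized flag type quotients of Li and Oort [22, §§3–4] provide a polarization $\eta$ of $E^h$ of $p$-power degree, a projective variety $S$ of dimension $d$, and an isogeny $E^h\times S\to\mathcal B$ with two properties. The polarization $\eta$ descends to a principal polarization of $\mathcal B$, and the classifying map of $\mathcal B$ is generically finite onto its image.

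Write $A[p^\infty]$ as the orthogonal product of an ordinary group $X_0$ and a supersingular group $X_1$. Polarized supersingular isocrystals of the same rank over $k$ are isomorphic. Hence there is a quasi-isogeny
$$A[p^\infty]\times S\longrightarrow X_0\times\mathcal B[p^\infty]$$
compatible with the polarizations. It is induced by a $p$-power quasi-isogeny from $A\times S$ to an abelian scheme, which inherits a principal polarization and a level structure. The Hodge bundle of this scheme is the sum of that of $\mathcal B$ and a trivial bundle. The assertions now follow from (2.2) and the ampleness of $\lambda_1$, both applied in dimension $h$. $\square$

## 3. Families of cycles and their squares

In this section and the next, we assume that $3\le n\le g\le5$.

**3.1.** *The square of a family.* Let $P=P^n\subset R^nf_*\mathbf Q$ be the primitive local system on $\mathcal A_{\mathbf C}$, and let $\langle\ ,\ \rangle$ be its polarization. For $Y\to\mathcal A_{\mathbf C}$ and a local system $V$ on $Y$, we have
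$$H^i(\mathcal X_Y,f^*V)=\bigoplus_jH^{i-j}(Y,R^jf_*\mathbf Q\otimes V),\tag{3.1}$$
where multiplication by $m$ on $\mathcal X_Y$ acts as $m^j$ on the summand of index $j$. Let $\varepsilon\in H^n(\mathcal X_Y,f^*P)$ be the class of index $n$ given by the tensor in $P\otimes P$ dual to $\langle\ ,\ \rangle$. It is compatible with base change.

By a *family of cycles* we mean a smooth equidimensional complex variety $Y$, a projective morphism $\pi:Y\to\mathcal A_{\mathbf C}$, and a class $Z\in CH^{g-r}(\mathcal X_Y)$, with $1\le r\le n/2$. Put
$$s:=n-2r,\qquad d:=s+\dim\mathcal A_{\mathbf C}-\dim Y,$$
and define
$$z:=f_*([Z]\cup\varepsilon)\in H^s(Y,P),\qquad q:=\langle z\cup z\rangle\in H^{2s}(Y,\mathbf Q).$$

The class $q$ is algebraic. To see this, let $\theta$ be the symmetric divisor class on $\mathcal X$, trivial on the zero section, which represents the polarization. On $\mathcal X\times_{\mathcal A}\mathcal X$, the class $\langle p_1^*\varepsilon\cup p_2^*\varepsilon\rangle$ has degree and index $2n$, so it is determined by its restriction to a fiber. By the invariant theory of the symplectic group, it equals a polynomial $u$, with rational coefficients, in $p_1^*\theta$, $p_2^*\theta$ and $(p_1+p_2)^*\theta$. The class $u$ is defined over $W$, and it represents the same tensor on the fibers in characteristic $p$. Up to sign, $q$ is the class of
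$$Q:=(f\times f)_*(p_1^*Z\cdot p_2^*Z\cdot u).\tag{3.2}$$

We call
$$\Phi:=\sum_{\gamma\in G}\gamma_*\pi_*q\in H^{2d}(\mathcal A_{\mathbf C},\mathbf Q)$$
the *square* of the family. For $g\le5$, every $G$-invariant algebraic cohomology class on $\mathcal A_{\mathbf C}$ is a polynomial in the $\lambda_i$ (Canning, Oprea and Pandharipande [3, Proposition 7]). We regard $\Phi$ as such a polynomial, so that it makes sense in characteristic $p$.

**3.2.** *Reduction modulo $p$.*

**Proposition 3.2.1.** *Let $A$ be the geometric generic fiber over $\mathcal N_h$, with $h<g$. Suppose there is a family of cycles with square $\Phi$, and an isogeny family $S$ of $A$ of dimension $d$, such that $\int_S\Phi\ne0$. Then $\mathfrak h^n(A)$ is divisible.*

*Proof.* Replacing $Y$ by the disjoint union of its translates under $G$, we may assume that $\Phi=\pi_*q$. The family is defined over a finite extension of the fraction field of $W$. Let $R$ be its ring of integers. Extend $Y$ to a scheme $\mathcal Y$ which is flat over $R$ and projective over $\mathcal A_R$.

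Write $Z$ as a rational combination of components of Chern characters of vector bundles, and extend these bundles to coherent sheaves on $\mathcal X_{\mathcal Y}$. After blowing up $\mathcal Y$ in its special fiber and taking strict transforms, we may assume that the sheaves are flat over $\mathcal Y$ (Raynaud and Gruson [27]). Since $f$ is smooth, they then have finite locally free resolutions. Thus $Z$ extends as a polynomial in Chern classes, and (3.2) defines an operational Chow class $Q$ on $\mathcal Y$.

The scheme $\mathcal A$ has a smooth compactification over $W$ whose boundary has relative normal crossings [11, IV.6]. Specialization therefore identifies the cohomology of its two geometric fibers, compatibly with cycle classes. The cycle $\pi_*(Q\cap[Y])$ specializes to $\pi_*(Q\cap[\mathcal Y_k])$ by [12, §20.3]. So the latter cycle has class $\pm\Phi$.

Since $\mathcal A_k$ is smooth, the refined intersection product of $[S]$ and $[\mathcal Y_k]$ is a class
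$$\beta\in CH_s(S\times_{\mathcal A_k}\mathcal Y_k)$$
[12, §8.1]. The fiber product is projective, and the projection formula gives
$$\deg(Q\cap\beta)=\pm\int_S\Phi\ne0.$$
Hence $Q$ has nonzero degree on some $s$-dimensional subvariety of the fiber product. Let $T$ be a smooth projective alteration of this subvariety.

As $T$ maps to $S$, there is an isogeny $A\times T\to\mathcal X_T$ which multiplies the polarization by a scalar. The pullback of $Z$ lies in $CH^{g-r}(A\times T)$, and defines a morphism
$$\alpha:\mathfrak p^n(A)\longrightarrow\mathfrak h(T)(-r).$$
Since $\dim T=n-2r$, its transpose is a morphism $\alpha^t:\mathfrak h(T)(-r)\to\mathfrak p^n(A)$. Let $(e_i)$ and $(e_i^\vee)$ be dual bases of $P^n(A)$. By (3.2), the degree of $Q$ on $T$ is a nonzero multiple of
$$\sum_i\int_T\alpha(e_i)\cup\alpha(e_i^\vee)=\pm\operatorname{Tr}\big(\alpha^t\alpha\mid P^n(A)\big).$$
This trace is therefore a nonzero rational number.

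The endomorphism $\alpha^t\alpha$ is defined over a finite extension of the function field of $\mathcal N_h$. It thus commutes with an open subgroup of $\mathrm{Sp}_{2g}(\mathbf Z_\ell)$, under which $P^n(A)$ is absolutely irreducible. So it acts on $P^n(A)$ as a nonzero rational scalar, and Kimura's theorem shows that it is invertible. Hence $\mathfrak p^n(A)$ is a summand of $\mathfrak h(T)(-r)$. Since $r\ge1$, we conclude by (2.1). $\square$

**3.3.** *Nonvanishing.* Let $d$ be $1$ or $2$. Embed the Satake compactification of $\mathcal A_{\mathbf C}$ by a multiple of $\lambda_1$, and let $B$ be a very general linear section of dimension $d$. The boundary has codimension $g>d$, so $B$ is a smooth projective subvariety of $\mathcal A_{\mathbf C}$. Its fundamental group maps onto that of $\mathcal A_{\mathbf C}$ [14, II.1.2].

**Lemma 3.3.1.** *Consider a family of cycles with $Y$ connected, $\pi$ surjective, and $d\in\{1,2\}$. Suppose that $z$ restricts to a nonzero class on $Y_B:=\pi^{-1}(B)$. If $s>2$, suppose also that this class is primitive with respect to an ample divisor. Then $\Phi$ is a nonzero multiple of $\lambda_1^d$.*

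*Proof.* By Bertini's theorem, $Y_B$ is a smooth connected projective variety of dimension $s$. We have $H^0(Y_B,P)=0$, so $H^{2s}(Y_B,P)=0$, and the restriction of $z$ is automatically primitive if $s\le2$. It is a rational class of type $(n-r,n-r)$. The Hodge–Riemann relations with coefficients in a polarized variation of Hodge structure (Deligne; see [28, §2]) give
$$\int_B\pi_*q=\int_{Y_B}\langle z\cup z\rangle\ne0.$$
The translates of $B$ under $G$ belong to the same connected family of complete linear sections, so they are homologous to $B$. Thus $\int_B\Phi\ne0$. By (2.2), $\Phi$ is a multiple of $\lambda_1^d$. $\square$

Call a cohomology class, with coefficients in a rational local system, *generically zero* if it vanishes on a dense Zariski open subset. By transfer, this can be tested after a dominant, generically finite pullback.

**Lemma 3.3.2.** *The pullback of a generically zero class by any morphism of smooth complex varieties, or of smooth Deligne–Mumford stacks, is generically zero.*

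*Proof.* Pass to étale charts, and factor the morphism through its graph. It suffices to treat the restriction of a class $\xi$ to a smooth irreducible divisor $D$ with equation $t=0$. After removing a closed subset not containing $D$, we may assume that $\xi$ vanishes off $D$. Then $\xi|_D$, which is up to a constant the residue of $\xi\cup[dt/t]$, is zero. $\square$

## 4. Three families of curves

Throughout this section we work over $\mathbf C$.

**Proposition 4.1.** *Let $n=3$. For $g=3$, $4$, $5$, there is a family of cycles whose square is a nonzero multiple of*
$$\lambda_1,\qquad\lambda_1^2,\qquad3\lambda_1^2\lambda_2-2\lambda_1\lambda_3,$$
*respectively.*

*Proof.* Let $Y$ be a smooth quasiprojective alteration of the moduli stack of genus $g$ curves of compact type, over which the curve has a section and its Jacobian has a level structure. The Torelli map $\pi:Y\to\mathcal A_{\mathbf C}$ is projective. Let $Y^\circ$ be the locus of smooth curves, and let $Z$ be the closure of the family of their Abel–Jacobi images.

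On $Y^\circ$, the class $z\in H^1(Y^\circ,P^3)$ is, up to a nonzero constant, the class of the primitive part of the Ceresa normal function. Morita computed the self-intersection of this class to be $(8g+4)\lambda_1$, in a suitable normalization (see Hain and Reed [16, Theorem 7]). Thus
$$q|_{Y^\circ}=a\lambda_1,\qquad a\ne0.\tag{4.1}$$
It follows that $q-a\lambda_1$ is a combination of classes of divisors contained in $Y\setminus Y^\circ$. These have dimension $3g-4$. They map to the locus of products of Jacobians, which has dimension $3g-5$, so $\pi_*$ kills them.

Hence $\Phi$ is a nonzero multiple of $\lambda_1[J_g]$, where $J_g$ is the closed Torelli locus. The class $[J_g]$ is a polynomial in the $\lambda_i$ by [3, Proposition 7]. Up to a nonzero factor it equals $1$, $8\lambda_1$ and $72\lambda_1\lambda_2-48\lambda_3$ in the three cases (Faber [8]). $\square$

The next proof reduces Abel–Prym curves to the Ceresa cycle by degeneration. This idea is due to Fakhruddin [9].

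**Proposition 4.2.** *Let $g=5$ and $n=4$. There is a family of cycles whose square is a nonzero multiple of $\lambda_1^2$.*

*Proof.* Let $\mathcal R$ be the smooth irreducible stack of connected étale double covers $\widetilde C\to C$, where $C$ is stable of genus $6$ and $\widetilde C$ is of compact type. Write $\sigma$ for the covering involution. The Prym varieties form a principally polarized abelian scheme over $\mathcal R$. Its classifying map is dominant and generically finite (Donagi and Smith [7]).

On smooth fibers we have the Abel–Prym map $\phi(y)=y-\sigma y$. It extends to the whole universal curve, because a rational section of an abelian scheme over a smooth complex variety is regular. Integrating $\phi^*\varepsilon$ along the fibers gives $z\in H^2(\mathcal R,P^4)$. We claim that $z$ is not generically zero.

Choose a smooth projective curve $B_0$ carrying a family of smooth pointed curves $(C_b,c_b)$ of genus $3$, with monodromy of finite index in $\mathrm{Sp}_6(\mathbf Z)$. A finite cover of a general linear section of the moduli space of abelian threefolds will do, since the products have codimension two. Let $z_0\in H^1(B_0,P^3)$ be the class of this family. By (4.1), $z_0\ne0$.

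Fix also a connected étale double cover $\widetilde D\to D$ of a smooth curve of genus $3$, with Prym surface $A_0$. For $(b,x)\in B_0\times\widetilde D$, attach two copies of $(C_b,c_b)$ to $\widetilde D$, at $x$ and at $\sigma x$. This defines a morphism $B_0\times\widetilde D\to\mathcal R$, with Prym variety $J(C_b)\times A_0$.

By continuity, $\phi$ has the usual differential on each component, and $\phi\circ\sigma=-\phi$. So, up to translation by a $2$-torsion section, which does not change $\varepsilon$, it is given by
$$y\mapsto(0,\,y-\sigma y)\ \text{ on }\widetilde D,\qquad y\mapsto\pm(y-c_b,\,x-\sigma x)\ \text{ on the two copies of }C_b.$$
Consider the component of the pullback of $z$ in the summand $P^3(J(C_b))\otimes H^1(A_0)$ of $P^4$. The curve $\widetilde D$ contributes nothing. The two copies of $C_b$ contribute equally, since $[-1]^*\varepsilon=\varepsilon$. The component is therefore $\pm2\,z_0\otimes z_1$, where $z_1\in H^1(\widetilde D)\otimes H^1(A_0)$ is the nonzero class of the Abel–Prym map of $\widetilde D$.

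A generically zero class in $H^2(B_0\times\widetilde D,P^3)$ is a sum of Gysin images of flat sections of $P^3$ on normalized curves. A curve dominating $B_0$ has no nonzero flat sections. The remaining curves are fibers, and their Gysin images come from $H^2(B_0,P^3)=0$. Hence $z_0\otimes z_1$ is not generically zero, and the claim follows from Lemma 3.3.2.

Now choose a smooth connected variety $Y$, projective and generically finite over $\mathcal A_{\mathbf C}$, whose function field contains that of $\mathcal R$, compatibly with the Prym map. We choose it so that a dense open subset $U$ maps to $\mathcal R$ and is quasi-finite over $\mathcal A_{\mathbf C}$. Let $Z$ be the closure of the family of Abel–Prym curves over $U$. Then $s=d=2$, and $z|_U\ne0$. By the Lefschetz theorem for quasi-finite maps [14, II.1.2], the restriction
$$H^2(U,P^4)\longrightarrow H^2(U\cap Y_B,P^4)$$
is injective. Lemma 3.3.1 completes the proof. $\square$

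**Proposition 4.3.** *Let $n=g$ be $4$ or $5$. There is a family of cycles whose square is a nonzero multiple of $\lambda_1$.*

*Proof.* Let $j:\Theta\to X$ be a symmetric theta divisor of a general principally polarized abelian variety of dimension $g$, and let
$$K:=\ker\big(j_*:H^{g-1}(\Theta)\to H^{g+1}(X)\big).$$
There is a smooth projective variety $F$ of dimension $g-3$, and a family $\Xi$ of curves on $\Theta$ parametrized by $F$, such that
$$\Xi^*:K\longrightarrow H^{g-3}(F)\quad\text{is injective.}\tag{4.2}$$
For $g=4$, this is the dual of the theorem of Izadi and van Straten [17] that $K$ lies in the Abel–Jacobi image of a family of curves; we restrict their family to an ample curve in its base. For $g=5$, Izadi, Tamás and Wang [18] construct a family over a connected surface whose Abel–Jacobi image, together with $\theta\cdot H^2(X)$, spans a space containing $K$. This gives (4.2), since the intersection form is nondegenerate on $K$, and $K$ is orthogonal to $\theta\cdot H^2(X)$.

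Apply this at the geometric generic point of $\mathcal A_{\mathbf C}$, and spread out. We obtain surjective projective morphisms of smooth connected varieties
$$Y\xrightarrow{\ \rho\ }Y'\longrightarrow\mathcal A_{\mathbf C}.$$
Here $Y'$ is generically finite over $\mathcal A_{\mathbf C}$, the scheme $\mathcal X_{Y'}$ has a relative symmetric theta divisor $\Theta$, and the generic fiber of $\rho$ is $F$. Let $Z$ be the closure of the image of $\Xi$ in $\mathcal X_Y$. Then $s=g-2$ and $d=1$.

Let $B'\subset Y'$ be the inverse image of the curve $B$. Proper special subvarieties of $\mathcal A_{\mathbf C}$ are countable in number and have codimension at least two, so $B$ avoids them all. In particular, $P^g(\mathcal X_t)$ is a simple Hodge structure for every $t\in B'$. Let $B^\circ\subset B'$ be a dense affine open subset over which $\Theta$ and $Y$ are smooth, $\Xi$ is defined, and (4.2) holds. Let
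$$e\in H^g(\Theta_{B^\circ},P)$$
be the restriction of $\varepsilon$.

We first show that $e\ne0$. By (3.1), we have $\theta^{g+1}=0$ and $\langle\varepsilon\cup\varepsilon\rangle=c\,\theta^g$. The constant $c$ is nonzero, because the cup product on $P^g$ is a nonzero multiple of $\langle\ ,\ \rangle$. Also $[\Theta]=\theta+\lambda_1/2$ [16, Proposition 2]. If $M$ is a resolution of $\Theta_{B'}$, it follows that
$$\int_M\langle\varepsilon\cup\varepsilon\rangle=\frac{c\,g!}{2}\int_{B'}\lambda_1\ne0.\tag{4.3}$$
Suppose $e=0$. Then $\varepsilon|_M$ is a sum of Gysin images from resolutions $D_i$ of components of fibers of $M\to B'$. By (4.3), $\varepsilon$ has nonzero restriction to some $D_i$. This gives a nonzero morphism of Hodge structures $P^g(\mathcal X_t)\to H^g(D_i)$. It kills $H^{g,0}$, since $\dim D_i=g-1$. This contradicts the simplicity of $P^g(\mathcal X_t)$.

Next we locate $e$ in the Leray spectral sequence. By the weak Lefschetz theorem, primitive classes of degree $g$ vanish on a smooth theta divisor. As $B^\circ$ is an affine curve, $e$ therefore lies in $H^1(B^\circ,\mathcal H\otimes P)$, where $\mathcal H$ is the local system with fibers $H^{g-1}(\Theta_t)$. Over $B^\circ$ we have $j_*e=\varepsilon\cup\theta$. This class has degree and index $g+2$ in (3.1), and it vanishes on the fibers, so it is zero. Since $\mathcal H$ is the direct sum of $K$ and a subsystem on which $j_*$ is bijective, we obtain
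$$e\in H^1(B^\circ,K\otimes P).$$
By Deligne's semisimplicity theorem, the injection of local systems (4.2) is split. Hence $\Xi^*e\ne0$. But $\Xi^*e$ is the restriction of $z$ to $\rho^{-1}(B^\circ)$, so $z|_{Y_B}\ne0$. For $g=4$, Lemma 3.3.1 now applies.

For $g=5$ we must consider primitivity. The absolutely irreducible variation $P^5$ has Hodge level $5$, so it cannot occur in $R^1\rho_*\mathbf Q$, which has level at most one. Thus every class in $H^1(Y_B,P)$ is, over $B^\circ$, the pullback of a class in $H^1(B^\circ,P)$. The latter has no residues, since its pullback extends. So $\rho^*:H^1(B',P)\to H^1(Y_B,P)$ is surjective, and by duality
$$\rho_*:H^5(Y_B,P)\longrightarrow H^1(B',P)$$
is injective.

Let $L$ be an ample divisor on $Y$. If $\rho_*(L\cup z)$ vanishes on $B'$, then $z|_{Y_B}$ is primitive, and Lemma 3.3.1 applies to $(Y,Z)$. Otherwise it applies to the family $(Y',\rho_*(L\cdot Z))$, for which $r=2$ and $s=d=1$. $\square$

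## 5. The slope criterion

**Theorem 5.1.** *Let $A$ be an abelian variety of dimension $g\le5$ over an algebraically closed field of characteristic $p>0$. For every $n\ge1$, conditions* (a), (b) *and* (c) *are equivalent to each other, and to the divisibility of $\mathfrak h^n(A)$.*

*Proof.* By Lemma 2.1.1, it suffices to show that (a) implies (c). For $n>g$ this is Bloch's theorem [2]. For $n=1$, condition (a) forces $A=0$. For $n=2\le g$, it forces $A$ to be supersingular, hence isogenous to a power of a supersingular elliptic curve $E$. The cohomology of $\mathfrak h^1(E)^{\otimes2}$ is spanned by algebraic classes, so Kimura's theorem gives
$$\mathfrak h^1(E)^{\otimes2}\cong\mathbf 1(-1)^{\oplus4}.\tag{5.1}$$
Therefore $\mathfrak h^2(A)$ is divisible.

Now let $3\le n\le g$, and put $h:=g-n+2$. The conditions are invariant under isogeny, so we may assume that $A$ is principally polarized. By Lemmas 2.1.1 and 2.2.1, we may further assume that $A$ is the geometric generic fiber over $\mathcal N_h$. Let $S$ be the isogeny family of Lemma 2.3.1. Section 4 supplies families of cycles with the following squares, up to nonzero factors.

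| $(g,n)$ | $h$ | $\dim S$ | $\Phi$ | Proposition |
|---|---|---|---|---|
| $(3,3)$ | $2$ | $1$ | $\lambda_1$ | 4.1 |
| $(4,4)$, $(5,5)$ | $2$ | $1$ | $\lambda_1$ | 4.3 |
| $(4,3)$ | $3$ | $2$ | $\lambda_1^2$ | 4.1 |
| $(5,4)$ | $3$ | $2$ | $\lambda_1^2$ | 4.2 |
| $(5,3)$ | $4$ | $4$ | $3\lambda_1^2\lambda_2-2\lambda_1\lambda_3$ | 4.1 |

In the last case $\lambda_4=0$ on $S$. By (2.2) we then have $\lambda_1\lambda_3=\lambda_1^4/8$ on $S$, and so
$$3\lambda_1^2\lambda_2-2\lambda_1\lambda_3=\tfrac54\lambda_1^4.$$
Thus $\int_S\Phi\ne0$ in every case, and Proposition 3.2.1 shows that $\mathfrak h^n(A)$ is divisible. $\square$

**Corollary 5.2.** *Let $A$ be isogenous to a product of abelian varieties $A_i$ of dimension at most four, all of whose slopes lie in $\{0,\frac12,1\}$. Then $A$ satisfies the slope criterion. In particular, every product of elliptic curves and abelian surfaces does.*

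*Proof.* Let $f_i$ be the $p$-rank of $A_i$. We may assume that $n\le\dim A$ and that (a) holds. Then $n\ge2+\sum f_i$. Consider a Künneth summand $\bigotimes\mathfrak h^{n_i}(A_i)$ of $\mathfrak h^n(A)$. If $n_i\ge f_i+2$ for some $i$, it is divisible by Theorem 5.1.

Otherwise $n_i=f_i+1$ for at least two indices, say $i=1,2$. Theorem 5.1, applied to $A_i\times E$ with $E$ supersingular, shows that $\mathfrak h^{n_i}(A_i)\otimes\mathfrak h^1(E)$ is divisible for both indices. Take the tensor product and use (5.1). We find that
$$\big(\mathfrak h^{n_1}(A_1)\otimes\mathfrak h^{n_2}(A_2)\big)(-1)^{\oplus4}\cong M(-2)$$
with $M$ effective. Hence $\mathfrak h^{n_1}(A_1)\otimes\mathfrak h^{n_2}(A_2)$ is divisible, and so is the Künneth summand. $\square$

**Corollary 5.3.** *On an abelian threefold $A$ of $p$-rank at most one, homological and algebraic equivalence agree on $CH^2(A)$. In particular, the Ceresa cycle of a curve of genus three and $p$-rank at most one is torsion modulo algebraic equivalence.*

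*Proof.* By [1], $CH^2(A)$ is the sum of the groups $CH^2(\mathfrak h^i(A))$ for $i=2,3,4$. The Fourier transform identifies the first with a group of zero-cycles of degree zero, so it is algebraically trivial. It identifies the last with the group of symmetric divisor classes, which injects into cohomology.

The hypothesis on the $p$-rank gives (a) for $n=3$. By Theorem 5.1, $\mathfrak h^3(A)$ is a summand of $\mathfrak h(D)(-1)$ for a smooth projective variety $D$. Thus $CH^2(\mathfrak h^3(A))$ is the image, under a correspondence, of a group of homologically trivial divisor classes on $D$. These are algebraically trivial up to torsion. $\square$

*Remark* 5.4. The bound on the dimension reflects the supply of cycles. For $g=6$ and $n=3$, the square of the family of Jacobians has codimension $7$, while the isogeny families of Lemma 2.3.1 have dimension $6$. The slope criterion remains open in general for $g\ge6$.
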